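# Epipelagic Hecke eigenvalues are θ-connections, for every stable grading

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yun conjectured that the Hecke eigenvalue of an epipelagic automorphic datum is a θ-connection. Chen and Yi proved this for inner stable gradings whose Kac coordinate $s_0$ is positive on both $\mathfrak g$ and $\check{\mathfrak g}$. We prove it for all stable gradings, inner or outer, and determine which θ-connections occur. This includes the twisted Frenkel–Gross connections. We also prove the two conjectures of Chen and Yi for $s_0=0$.

## 1. Introduction

### 1.1 Setting

Let $G$ be a pinned, simple, simply connected complex group, with maximal torus $T$, Weyl group $W$ and root system $\Phi$. Let $\sigma$ be a pinned automorphism of order $e\in\{1,2,3\}$. It also acts on the dual group $\check G$, which is adjoint. Let $\rho\in\mathfrak t^*=\check{\mathfrak t}$ and $\rho^\vee\in\mathfrak t$ be the half sums of the positive roots and coroots of $G$.

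Let $C=\mathbb G_m$, with coordinate $z=t^{1/e}$, and put $\zeta_n=\exp(2\pi i/n)$. A function $a(z)$ is *equivariant* if $a(\zeta_ez)=\sigma a(z)$. Connections on $C$, their sections and their isomorphisms are always taken to be equivariant. Let $\mathfrak L$ and $\check{\mathfrak L}$ be the Lie algebras of equivariant Laurent polynomials with values in $\mathfrak g$ and $\check{\mathfrak g}$.

Fix a regular elliptic number $m$ of $(W,\sigma)$. It is divisible by $e$. These numbers index both the admissible parahoric subgroups and the stable gradings in the outer class of $\sigma$ [RLYG, RY].

Let $x\in\mathfrak t^\sigma$ and $\check x\in\check{\mathfrak t}^\sigma$ be points of the closed fundamental alcoves that are conjugate to $\rho^\vee/m$ and $\rho/m$ under the extended affine Weyl groups. Grade $\check{\mathfrak L}$ by
$$\deg(t^kv)=m\,(k+\alpha(\check x))\qquad(v\text{ of }\check{\mathfrak t}^\sigma\text{-weight }\alpha),$$
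and grade $\mathfrak L$ in the same way using $x$. Evaluation at $z=1$ identifies $\check{\mathfrak L}_j$ with the $\zeta_m^j$-eigenspace of $\theta=\exp(2\pi i\check x)\sigma$. This is the stable grading. Let $L$ and $\check G_0$ be the connected subgroups of the loop groups with Lie algebras $\mathfrak L_0$ and $\check{\mathfrak L}_0$.

**The automorphic side.** Let $P_0$ and $P_\infty$ be the parahoric subgroups at $0$ and $\infty$ given by $\mathfrak L_{\ge0}$ and $\mathfrak L_{\le0}$. Put $V=P_\infty(1)/P_\infty(2)=\mathfrak L_{-1}$. The stack $\mathrm{Bun}$ of bundles with levels $P_0$ and $P_\infty(2)$ contains $V$ as an open orbit.

For a stable $\phi\in V^*$, the exponential $D$-module $\mathcal L_\phi$ on $V$ extends cleanly to a Hecke eigensheaf $\mathcal A_\phi$ [Yun, §3]. Its eigenvalue $\mathcal E_\phi$ is a $\check G$-connection on $C$. As in [Ch, CY], we use Yun's results in their de Rham form.

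**The spectral side.** The θ-connection of a stable $X\in\check{\mathfrak L}_1$ is
$$\nabla^X=t\partial_t+X(z).$$
Up to rescaling $X$, this is the definition in [Ch]. For $e=1$ it is $d+(X_1+tX_{1-m})\,dt/t$ in the notation of [CY], so $X(0)=X_1$.

We regard a functional $\phi$ as a $\mathfrak g^*$-valued function $\phi(z)$, where $\phi(a)$ is minus the constant term of $\langle\phi(z),a(z)\rangle$. We say that $X$ *matches* $\phi$ if $X(1)$ and $\phi(1)$ have the same image in $\check{\mathfrak t}/W$. Other sign conventions for $\mathcal L_\phi$ or the Satake equivalence only replace $\phi$ by $-\phi$ here.

We use two standard facts [RLYG, Lemma 13; CY, §3.1; Pa, Theorem 3.5]. The first also holds for $\mathfrak L$.

* **(V1)** $X$ is stable if and only if $X(1)$ is regular semisimple. Then $\theta$ fixes no nonzero vector in the centralizer of $X(1)$ and permutes its roots freely. Hence $\dim\check{\mathfrak L}_0=|\Phi|/m$.
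* **(V2)** The quotients $V^*/\!/L$ and $\check{\mathfrak L}_1/\!/\check G_0$ embed in $\check{\mathfrak t}/W$ with the same image $\mathfrak c$. Both quotient maps have sections.

Put $H=\check G^\sigma$, which is connected, and $\mathfrak h(j)=\mathfrak h\cap\check{\mathfrak L}_j$. Since $\check x$ lies in the closure of an alcove with vertex $0$,
$$k>0\Rightarrow\deg(t^kv)\ge0,\qquad k<0\Rightarrow\deg(t^kv)\le0.\tag{1}$$
So every $X\in\check{\mathfrak L}_1$ is a polynomial in $z$, with $X(0)\in\mathfrak h(1)$.

Write $\check{\mathfrak L}_0=\mathfrak r^-\oplus\mathfrak h(0)\oplus\mathfrak r$ according to the sign of the exponent of $t$. Let $Q=H(0)\exp\mathfrak r$ be the corresponding parabolic subgroup of $\check G_0$. The Kac coordinate $s_0$ of $\theta$ is positive exactly when $\mathfrak r=0$.

### 1.2 Previous results

Yun's conjecture [Ch, Conjecture 1.1] predicts $\mathcal E_\phi\cong\nabla^X$ for all $\sigma$ and $m$.

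* Zhu [Zh] proved it for $e=1$ and $m$ the Coxeter number. This identifies the connections of [FGr] and [HNY] for split groups.
* Chen and Yi [CY] proved it for $e=1$ when $s_0>0$ on both $\mathfrak g$ and $\check{\mathfrak g}$, using the physical rigidity theorem of Hohl and Jakob [HJ].

To my knowledge, the second result is the strongest available. The later work of Xu and Yi [XY] keeps its hypotheses. For $s_0=0$, Chen and Yi observed that some matching $X$ have the wrong monodromy, and they made two conjectures to correct the statement [CY, §9.1]. Outer gradings are explicitly left aside in [Zh] and [CY].

### 1.3 New results

**Theorem A.** *Let $\sigma$ and $m$ be arbitrary. There is a unique $H(0)$-orbit $\mathcal O_P\subset\mathfrak h(1)$ such that, for all stable $\phi$ and $X$,*
$$\mathcal E_\phi\cong\nabla^X\iff X\text{ matches }\phi\ \text{ and }\ X(0)\in\mathcal O_P.$$
*For every stable $\phi$ such vectors $X$ exist, and they form one $Q$-orbit. The codimension of $\mathcal O_P$ is $\dim\mathfrak r$.*

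**Corollary B.**

1. *If $s_0>0$ on $\check{\mathfrak g}$, then $\mathcal E_\phi\cong\nabla^X$ for every matching stable pair.*
2. *If $s_0=0$ on $\check{\mathfrak g}$, then for generic $X$ the connection $\nabla^X$ is not isomorphic to any $\mathcal E_\phi$.*
3. *Every $\mathcal E_\phi$ is cohomologically rigid.*

**Theorem C.** *Let $e=1$, and let $\underline u_P$ be the unipotent class attached to the parahoric in [Yun, §4]. Then $\exp\mathcal O_P\subset\underline u_P$. For every stable $X$ there is $g\in\exp\mathfrak r^-$ with $(gX)(0)\in\mathcal O_P$.*

For $e=1$, the space $\mathfrak r^-$ is the $\check{\mathfrak g}(m)$ of [CY]. So Theorems A and C prove both conjectures of [CY, §9.1].

Every outer case is new. For the twisted Coxeter number, Corollary B(1) identifies the twisted Frenkel–Gross connection with the Kloosterman connection of the quasi-split group. The new inner cases are the remaining infinite families in types $B,C,D$, together with
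$$E_6\ (m=3),\quad E_7\ (2),\quad E_8\ (2,3,4,5,8),\quad F_4\ (2,3),\quad G_2\ (2).$$

### 1.4 Method

Like [Zh] and [CY], we start from Beilinson–Drinfeld localization. We allow a finite-dimensional representation of $L$ at $0$ and let the centre act on coinvariants, as in the Gaudin model [FFR]. This gives many oper structures on $\mathcal E_\phi$, and it needs only the untwisted Feigin–Frenkel theorem.

One choice of representation bounds the monodromy at $0$ in the twisted case (§4). Another determines the underlying parahoric bundle (§6). Together these two pieces of information force the connection to be a θ-connection. Physical rigidity is not used.

## 2. Oper structures on the eigenvalue

### 2.1 The centre

Let $\{f,2\rho,p_1\}$ be the principal triple of $\check{\mathfrak g}$ given by the pinning, and let $\mathfrak s$ be the centralizer of $p_1$. Choose a basis $p_1,\dots,p_\ell$ of $\mathfrak s$ consisting of $\sigma$-eigenvectors of heights $d_i-1$. Put
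$$K_i=\{k\in\tfrac1e\mathbb Z: t^kp_i\in\check{\mathfrak L}\}.$$
Define $F_i\in\mathbb C[\check{\mathfrak g}]^{\check G}=\mathbb C[\mathfrak g^*]^G$ by $F_i(f+\sum c_jp_j)=c_i$.

Let $\mathbb V$ be the affine vertex algebra of $\mathfrak g$ at level $-h^\vee$. The Feigin–Frenkel theorem [Fr, Chapter 8] identifies its centre $\mathfrak z$ with the differential polynomials in the coefficients of an oper $\partial_t+f+\sum v_ip_i$. The identification has the following properties.

* **(FF1)** The Wakimoto homomorphism embeds $\mathbb V$ in a $\beta\gamma$-system tensored with a commutative $\check{\mathfrak t}$-valued field $b(t)$. It takes this oper to the gauge class of $\partial_t+f-b(t)$.
* **(FF2)** The Poisson structure on $\mathfrak z$ obtained by varying the level is a nonzero multiple of the Drinfeld–Sokolov structure.

The Wakimoto homomorphism is $\sigma$-equivariant [Sz]. By (FF1), so is the identification.

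A smooth critical-level module over the Kac–Moody extension $\hat{\mathfrak L}$ is a $\sigma$-twisted $\mathbb V$-module [Li]. It therefore carries fields $v_i(t)$ that commute with $\hat{\mathfrak L}$. After gauging by $\rho(t)$ and $\exp(p_1/2)$, the oper becomes
$$t\partial_t+f+\sum_iw_i(t)p_i,\qquad w_i(t)=t^{d_i}v_i(t)+\tfrac14\delta_{i1}=\sum_{k\in K_i}w_{i,k}t^k.\tag{2}$$
The operator $w_{i,k}$ has degree $-mk$ and PBW order at most $d_i$. Its symbol is the function on $\mathfrak L^*$ that sends $\gamma$ to the coefficient of $t^k$ in $F_i(\gamma(z))$.

### 2.2 Induced modules

The integral weights of $\hat{\mathfrak L}$ of level zero form the lattice $\mathbb X=X^*(T^\sigma)=X_*(\check T)_\sigma$. We embed it in $\check{\mathfrak t}^\sigma$ by averaging. Let $\hat\rho$ be the sum of the fundamental weights. It has level $h^\vee$.

Let $\mu\in\mathbb X$ be strictly dominant for $L$. Then $\Lambda=\mu-\hat\rho$ is integral, $L$-dominant and of critical level. Let $U$ be the irreducible $\hat{\mathfrak L}_0$-module of highest weight $\Lambda$. Put
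$$M=\operatorname{Ind}_{\hat{\mathfrak L}_{\ge0}}^{\hat{\mathfrak L}}U,\qquad M_\phi=M\Big/\sum_{a\in\mathfrak L_{<0}}(a-\phi(a))M\ \cong\ U.$$
Here $\phi$ is extended by zero to $\mathfrak L_{\le-2}$.

**Lemma 1.**

(a) *On $M$ we have $w_{i,k}=0$ for $k<0$, and $w_{i,0}=F_i(-\mu)$.*

(b) *The action of $w_{i,k}$ on $M_\phi\cong U$ is polynomial in $\phi$. It is zero for $k>d_i/m$, and it is the scalar $F_i(\phi(1))$ for $k=d_i/m$.*

*Proof.* (a) An endomorphism of positive degree kills $U$, and hence kills $M$. To compute $w_{i,0}$ we may use any highest weight vector of weight $\Lambda$.

Choose a basis of $\mathfrak n\subset\mathfrak g$ consisting of eigenvectors for $\mathfrak t^\sigma$ and $\sigma$. Write $\beta$ for their weights and $\exp(2\pi is_\beta)$ for their eigenvalues, with $0\le s_\beta<1$. The Wakimoto homomorphism sends $h\in\mathfrak t^\sigma$ to
$$\langle b,h\rangle-\sum\beta(h):\!a_\beta^*a_\beta\!:.$$
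Take the twisted Fock module with $b(t)=\nu/t$ whose vacuum is killed by $a_{\beta,k}$ for $k\ge0$ and by $a^*_{\beta,k}$ for $k>0$. The vacuum is a highest weight vector, and
$$\langle a_\beta(t)a_\beta^*(t')\rangle=\frac{(t'/t)^{s_\beta}}{t-t'}=\frac1{t-t'}-\frac{s_\beta}t+O(t-t').$$
So its $\mathfrak t^\sigma$-weight is $\nu+\sum s_\beta\beta$.

In each weight space the nonzero $s_\beta$ are symmetric under $s\mapsto1-s$. Hence $\sum s_\beta\beta=\rho-\rho_{\mathfrak g^\sigma}$. Since $\hat\rho|_{\mathfrak t^\sigma}=\rho_{\mathfrak g^\sigma}$, the weight is $\Lambda$ when $\nu=\mu-\rho$. By (FF1) the oper is $\partial_t+f-\nu/t$. Gauging by $\rho(t)$ gives $t\partial_t+f-\mu$, which proves (a).

(b) Since $w_{i,k}$ has degree $-mk$, its action on $M_\phi$ is a homogeneous polynomial of degree $mk$ in $\phi$. By the PBW bound, this polynomial has degree at most $d_i$. Its part of degree $d_i$ is the symbol evaluated at $\phi$. ∎

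Substituting a joint eigenvalue $\chi$ of the $w_{i,k}$ on $M_\phi$ into (2) therefore gives an oper $\nabla_\chi$ on $C$.

**Proposition 2.** *If $\phi$ is stable, then $\mathcal E_\phi\cong\nabla_\chi$ for every such $\mu$ and $\chi$.*

*Proof.* We follow [Zh, §2.2], with a vector bundle in place of the square root of the canonical bundle. We use two results of [BD, §§5.4–5.6, 7.8, 7.14].

(i) For $E\in\operatorname{Rep}\check G$ there is a canonical $\mathfrak z$-linear isomorphism $\mathrm{IC}_E\star\mathbb V\cong\mathbb V\otimes_{\mathfrak z}E_{\mathcal F}$, where $\mathcal F$ is the universal oper. It respects changes of coordinate and the symmetric tensor structure. By transport of structure it respects $\sigma$.

(ii) Localization intertwines convolution at a moving point with the Hecke functors.

Both statements concern only the loop group at the moving point. Our group scheme is constant over $C$, so they apply at points $c\in C$ for every $\sigma$.

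The basic central extension of the loop group at $0$ defines a $\hat P_0$-torsor on $\mathrm{Bun}$, of central charge one at every point of the curve [He]. Since $\Lambda$ is integral, $U$ is a representation of $\hat P_0$. Thus $M\otimes\mathbb V$, placed at $(0,c)$, localizes to a complex of untwisted $D$-modules on $\mathrm{Bun}$. This is the complex induced from the vector bundle associated with $U$.

The group $V$ acts on $\mathrm{Bun}$ and commutes with the Hecke correspondences. Apply $\otimes^{\mathbf L}_{\operatorname{Sym}V}\mathbb C_\phi$ to the localization. We get a $(V,\mathcal L_\phi)$-equivariant complex $\mathcal B$ with coherent cohomology. (This fixes our sign convention for $\mathcal L_\phi$.)

Its fibre at the base point is the space of derived $(\mathfrak L_{<0},\phi)$-coinvariants of $M$. This is $M_\phi$, because $M$ is free over $U(\mathfrak L_{<0})$. Outside the open orbit, $\phi$ is nontrivial on every stabilizer, so no nonzero equivariant complex is supported there [Yun, §3.1; CY, §7.2]. Therefore $\mathcal B=\mathcal A_\phi\otimes M_\phi$, up to shift.

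On coinvariants, inserting $a\in\mathfrak z$ at $c$ acts as the twisted field $a(t)$ on $M$, evaluated at $c$ [FS]. Let $A\subset\operatorname{End}M_\phi$ be the algebra generated by the $w_{i,k}$. Then $\mathfrak z$ acts on $\mathcal B$ through the $A$-family of opers $\mathcal F_A$ given by (2).

Now compute the Hecke transform of $\mathcal B$ in two ways: by the eigenproperty of $\mathcal A_\phi$, and by (i) and (ii). We obtain $A$-linear horizontal isomorphisms
$$M_\phi\otimes E_{\mathcal E_\phi}\cong M_\phi\otimes_AE_{\mathcal F_A}.$$
Pass to the nonzero quotient $M_\chi=M_\phi\otimes_A\mathbb C_\chi$. By tensor compatibility, the matrix coefficients define an equivariant horizontal algebra homomorphism
$$\mathcal O_{\operatorname{Isom}(\mathcal E_\phi,\nabla_\chi)}\longrightarrow\operatorname{End}(M_\chi)\otimes\mathcal O_C.$$
Its image is a horizontal commutative subalgebra, so it equals $A'\otimes\mathcal O_C$ for a commutative algebra $A'$. Any character of $A'$ gives the required horizontal section of $\operatorname{Isom}$. ∎

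## 3. A lemma on level one modules

Let $\Lambda_*$ be a fundamental weight of level one. If $\mathfrak g$ is not simply laced, take $\Lambda_*=\Lambda_0$. Let $\Omega$ be the irreducible $\hat{\mathfrak L}_0$-module of highest weight $\Lambda_*$. In this section $\theta$ denotes the stable automorphism of $\mathfrak g$.

**Lemma 3.** *If $S\subset L$ is the stabilizer of a stable vector $\gamma\in\mathfrak L_1$, then $(\operatorname{End}\Omega)^S=\mathbb C$.*

*Proof.* Let $T'$ be the centralizer of $\gamma(1)$, let $\mathsf R$ be its root lattice, and let $w$ be the action of $\theta$ on $T'$. Then $S=T'^w$.

*Simply laced $\mathfrak g$.* The space $\Omega$ is the top graded piece of the integrable module $L(\Lambda_*)$, which is a $\theta$-twisted module over the lattice vertex algebra of $\mathsf R$. We use its vertex operator description [KP; BK, §4].

Since $w$ has no fixed vectors, the zero mode of a root vector $e_\alpha$ acts on the Heisenberg vacuum space, which contains $\Omega$, as a nonzero multiple of an invertible operator $c_\alpha$. These operators are defined for all $\alpha\in\mathsf R$ and satisfy
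$$c_\alpha c_\beta\in\mathbb C^\times c_{\alpha+\beta},\qquad c_\alpha c_\beta c_\alpha^{-1}c_\beta^{-1}=\exp\big(\pm2\pi i((1-w)^{-1}\alpha,\beta)\big).$$
The zero modes of the root vectors span $\mathfrak L_0$. So the $c_\alpha$ preserve $\Omega$ and span $\operatorname{End}\Omega$.

The group $S$ acts on $c_\alpha$ by the character $\alpha$. If this character is trivial, then $(1-w)^{-1}\alpha$ is an integral weight. Then $c_\alpha$ is central, and hence scalar.

*Other types.* Here $e=1$. If $s_0>0$ on $\mathfrak g$, then $\dim\Omega=1$. By the tables of [RLYG, §7], the remaining cases are $G_2$ with $m=2$, $F_4$ with $m=2,3$, and $B_n$ with $k=2n/m\ge3$.

In the exceptional cases, $\Omega$ is the standard module of an ideal $\mathfrak{sl}_m\subset\mathfrak L_0$. So it suffices to show that $\mathfrak L_0^S=0$. For this it suffices that no root lie in $(1-w)\mathsf R$. The map $1-w$ multiplies squared lengths by $4$ if $m=2$, and by $3$ if $m=3$. In each case this factor exceeds the ratio of the squared root lengths.

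In type $B_n$, the module $\Omega$ is a half-spin module of $\mathfrak{so}(E')$, where $E'$ is the $(-1)$-eigenspace of $\theta\in\mathrm{SO}_{2n+1}$. We have $\dim E'=2\lceil k/2\rceil$; see the Kac coordinates in [CY, §3.4].

The operator $\gamma(1)^m$ has $k$ nonzero eigenvalues. Their eigenspaces are mutually orthogonal, and each meets every eigenspace of $\theta$ in a line. Changing sign on an even number of them gives an element of the image of $S$. The lifts of these elements span the even Clifford algebra of a nondegenerate subspace of $E'$ of codimension at most one. That algebra acts irreducibly on $\Omega$. ∎

## 4. Horizontal sections at 0

Let $h^0$ be the dimension of the space of equivariant horizontal sections of $\operatorname{ad}\mathcal E_\phi$ over $\mathbb C(\!(z)\!)$.

**Proposition 4.** *For stable $\phi$, we have $h^0\ge|\Phi|/m$.*

For $e=1$ this follows from Yun's results. The connection $\mathcal E_\phi$ is regular singular at $0$ with monodromy in $\underline u_P$, and the centralizer has dimension $|\Phi|/m$ [Yun, Theorem 4.5 and the proof of Proposition 5.2].

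*Proof for $e>1$.* Now $\mathfrak g$ is simply laced. We identify $\mathfrak g\cong\mathfrak g^*\cong\check{\mathfrak g}$ using the normalized invariant form and the pinnings.

**Step 1: choice of $U$.** Let $j$ be a node of the affine diagram that does not belong to $L$, and let $a_j^\vee$ be the level of $\Lambda_j$. The possible values are as follows [Kac, §6.1].

| type | $A_{2n-1}^{(2)}$, $D_{n+1}^{(2)}$ | $E_6^{(2)}$ | $D_4^{(3)}$ | $A_{2n}^{(2)}$ |
|---|---|---|---|---|
| $a_j^\vee$ | $1,2$ | $1,2,3,4$ | $1,2,3$ | $1,2$ |
| $h^\vee$ | $2n$ | $12$ | $6$ | $2n+1$ |

Outside type $A_{2n}^{(2)}$, take $\Lambda=-(h^\vee/a_j^\vee)\Lambda_j$, so that $\dim U=1$. In type $A_{2n}^{(2)}$, take $\Lambda=\Lambda_*-((h^\vee+1)/a_j^\vee)\Lambda_j$, so that $U$ is $\Omega$ twisted by a character. In both cases $\Lambda$ is integral and of critical level. Moreover $(\operatorname{End}U)^S=\mathbb C$ for every stable stabilizer $S$, by Lemma 3 in the second case.

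**Step 2: the $w_{i,k}$ with $k\ge d_i/m$ generate $\operatorname{End}_{\hat{\mathfrak L}}M$.** This adapts [CY, Appendix A.3].

The PBW symbol of an endomorphism is a $P_0$-equivariant polynomial map
$$s:\ \mathfrak P=\prod_{n\ge1}\mathfrak L_n\longrightarrow\operatorname{End}U.$$
Let $\pi(\gamma)$ be the collection of coefficients of the series $F_i(\gamma(z))$. Only exponents $k\in K_i$ with $k\ge d_i/m$ occur. The map $\pi$ has a section. Indeed, after moving $x$ to $-\rho^\vee/m$, the element $f+\sum_{k\ge d_i/m}c_{i,k}t^kp_i$ lies in $\mathfrak P$.

Suppose that the leading term $\gamma_1$ of $\gamma$ is stable. Then
$$\mathfrak L_{n+1}=\ker(\operatorname{ad}\gamma_1)_{n+1}\oplus[\gamma_1,\mathfrak L_n].$$
So $\gamma$ is $P_0$-conjugate to an element with leading term $\gamma_1$ that commutes with $\gamma_1$. Such an element is fixed by $S$, and therefore $s(\gamma)$ is scalar.

Such an element also defines an arc $\sum u^{n-1}\gamma_n(1)$ through a regular point of a Cartan subalgebra. The quotient by $W$ is étale there, so the arc is determined by $\gamma_1$ and $\pi(\gamma)$. By (V2), $\pi(\gamma)$ determines the $L$-orbit of $\gamma_1$. Thus it determines the $P_0$-orbit of $\gamma$.

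By density and the existence of the section, $s$ is a scalar polynomial in the coordinates of $\pi$. Subtracting the same polynomial in the $w_{i,k}$ lowers the order of the endomorphism. Induction finishes the step.

Hence, for each $k\in K_i$ with $k<d_i/m$, the module $M$ is killed by a polynomial
$$R_{i,k}=w_{i,k}-(\text{a polynomial in the }w_{i',k'}\text{ with }k'\ge d_{i'}/m).$$
For $k<0$ we take $R_{i,k}=w_{i,k}$. Let $\delta$ be the number of pairs $(i,k)$ with $k\in K_i$ and $0\le k<d_i/m$.

**Step 3: the Poisson brackets of the $R_{i,k}$ kill $M$.** The idea is familiar from [BD] and [FGa].

Replace $\Lambda$ by $\Lambda+\epsilon\Lambda_j/a_j^\vee$, where $\epsilon^2=0$. This gives a deformation $M_\epsilon$ of level $-h^\vee+\epsilon$, free over $\mathbb C[\epsilon]$. Lift the $v_i$ to $\sigma$-eigenvectors of the deformed vertex algebra. The commutator formula
$$[a_{(p)},a'_{(q)}]=\sum_{n\ge0}\binom pn(a_{(n)}a')_{(p+q-n)}$$
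holds on twisted modules, with fractional $p$ and $q$. By (FF2), the commutator of two lifted modes is therefore $\epsilon$ times their Drinfeld–Sokolov bracket, up to a fixed nonzero constant. The bracket is computed by the usual differential operator, applied to fractional powers of $t$. By the Leibniz rule, the same holds for polynomials in the modes.

Suppose that $R$ and $R'$ kill $M$. Their lifts map $M_\epsilon$ into $\epsilon M_\epsilon$, so both products of the lifts vanish. Thus $\{R,R'\}$ kills $M$. In particular it vanishes at any joint eigenvalue $\chi$ on $M_\phi$.

**Step 4: an index computation.** Let $\mathcal T$ and $\mathcal T'$ be the equivariant parts of $\mathfrak s(\!(z)\!)$ and $\mathfrak s^*(\!(z)\!)$. Pair them by the constant term, so that $dw_{i,k}=t^{-k}p_i^*$. Subscripts on these spaces refer to exponents of $t$.

At $\chi$ the bracket is given by a differential operator $\Pi:\mathcal T'\to\mathcal T$, described as follows [DS]. Each $\xi\in\mathcal T'$ has a unique lift $\tilde\xi$ along $\check{\mathfrak g}\cong\check{\mathfrak g}^*\to\mathfrak s^*$ such that $\nabla_\chi\tilde\xi$ is $\mathfrak s$-valued, and $\Pi\xi=\nabla_\chi\tilde\xi$. By Proposition 2, $h^0\ge\dim\ker\Pi$.

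The operator $\Pi$ is a polynomial in $t\partial_t$ with coefficients regular at $z=0$. So it preserves the $t$-adic filtrations. Its graded piece $\mathcal T'_k\to\mathcal T_k$ is injective unless $-k$ is an eigenvalue of $\operatorname{ad}(f+\sum w_{i,0}p_i)$.

In each height, the eigenvalues of $\sigma$ on $\mathfrak s$ are symmetric under inversion. Hence $\dim\mathcal T'_k=\dim\mathcal T_k$. It follows that $\Pi:\mathcal T'_{>n}\to\mathcal T_{>n}$ is bijective for large $n$.

Let $\mathcal N\subset\mathcal T'$ be the closed span of the differentials $dR_{i,k}$ at $\chi$. It contains $\mathcal T'_{>0}$ with codimension $\delta$. Its annihilator $\mathcal N^\perp$ has codimension $\delta$ in $\mathcal T_{\ge0}$ and contains $\mathcal T_{>n}$ for large $n$.

Step 3 says that $\Pi\mathcal N\subset\mathcal N^\perp$. Comparing the dimensions of $\mathcal N/\mathcal T'_{>n}$ and $\mathcal N^\perp/\mathcal T_{>n}$ gives
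$$\dim\ker\Pi\ \ge\ 2\delta-\dim\mathfrak s^\sigma=\#\{(i,k):k\in K_i,\ |k|<d_i/m\}.$$

Finally, grade $\check{\mathfrak L}$ by the point $-\rho/m$. The principal $\mathfrak{sl}_2$-module generated by $p_i$ has one basis vector of each height $n$ with $|n|<d_i$. For $k\in K_i$, its product with $t^k$ has degree $mk-n$. So the number above is $\dim\check{\mathfrak L}_0=|\Phi|/m$. ∎

## 5. Three lemmas on θ-connections

For stable $X$, let $c(X)$ be the codimension of $H(0)\cdot X(0)$ in $\mathfrak h(1)$. Call $X$ *special* if $c(X)=\dim\mathfrak r$.

**Lemma 5.** *We have $c(X)\le\dim\mathfrak r$ and*
$$\dim\mathfrak h^{X(0)}=\dim\mathfrak h(0)+2c(X)\le|\Phi|/m.$$
*Equality holds exactly when $X$ is special. In that case $\operatorname{ad}X:\mathfrak h(-1)^{X(0)}\to\mathfrak r$ is bijective.*

*Proof.* Put $n_j=\dim\mathfrak h(j)^{X(0)}$. Let $0\ne y\in\mathfrak h(j)^{X(0)}$ with $j<0$. Since $y$ is nilpotent and $X(1)$ is regular semisimple, $[X,y]\ne0$. This element vanishes at $z=0$ and has degree $j+1$. By (1), $j=-1$ and $[X,y]\in\mathfrak r$. Hence $n_j=0$ for $j\le-2$, and $\operatorname{ad}X$ embeds $\mathfrak h(-1)^{X(0)}$ in $\mathfrak r$.

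The cokernel of $\operatorname{ad}X(0):\mathfrak h(j)\to\mathfrak h(j+1)$ is dual to $\mathfrak h(-j-1)^{X(0)}$. So $c(X)=n_{-1}$, and
$$n_j=\dim\mathfrak h(j)-\dim\mathfrak h(j+1)+n_{-j-1}.$$
Sum over $j\ge0$, add $n_{-1}$, and use $|\Phi|/m=\dim\mathfrak h(0)+2\dim\mathfrak r$. ∎

In particular, the orbit of codimension two listed for $G_2$ in [CY, §3.1.3] does not come from a stable vector.

**Lemma 6.** *Let $Y\in\check{\mathfrak L}_{\le1}$ be polynomial in $z$, with stable degree one part $X$. Suppose that $N=Y(0)$ is nilpotent and $\dim\mathfrak h^N\ge|\Phi|/m$. Then $X$ is special and $t\partial_t+Y\cong\nabla^X$.*

*Proof.* By (1), $Y=X+r+N'$ with $r\in\mathfrak r$ and $N'\in\mathfrak h(\le0)$. So $N=X(0)+N'$.

Put $\lambda=m\check x$. The curve $a^{-1}\operatorname{Ad}(\lambda(a))N$ lies in $H\cdot N$, because nilpotent orbits are conical. It tends to $X(0)$ as $a\to\infty$. Hence $\dim\mathfrak h^{X(0)}\ge\dim\mathfrak h^N$. By Lemma 5, both dimensions equal $|\Phi|/m$. So $X$ is special and $X(0)\in H\cdot N$.

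Choose a graded complement $\mathfrak u$ to $[X(0),\mathfrak h]$ in $\mathfrak h$. Conjugating successively by elements of $\exp\mathfrak h(-1),\exp\mathfrak h(-2),\dots$, we may assume that $N'\in\mathfrak u$. These conjugations preserve $X$ and the hypotheses.

The point $X(0)$ is isolated in $(X(0)+\mathfrak u)\cap H\cdot N$, since the two tangent spaces meet in zero. The curve above lies in this intersection. Therefore $N'=0$.

By Lemma 5, $r=[X,y]$ for some $y\in\mathfrak h(-1)$. We have $[y,r]=0$ by (1). Hence $\operatorname{Ad}(\exp y)(X+r)=X$. ∎

**Lemma 7.** *Let $X$ and $X'$ be stable. If $\nabla^X\cong\nabla^{X'}$, then $X'\in Q\cdot X$. The converse holds if $X$ is special.*

*Proof.* Let $g(z)$ be an isomorphism, viewed in $\mathrm{GL}(\check{\mathfrak g})$. Both residues at $0$ are nilpotent. The lowest term of the gauge equation then shows that $g$ has no pole at $z=0$.

Put $u=t^{1/m}$ and $\lambda=m\check x$. Gauging by $\lambda(u)$ turns $m\nabla^X$ into $u\partial_u+muX(1)-\lambda$. By (V1), $\lambda$ has zero projection to the centralizer of $X(1)$. The usual formal diagonalization, by a transformation equal to $1$ at $u=\infty$, therefore gives
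$$u\partial_u+muX(1).\tag{3}$$

An intertwiner of two connections of the form (3) solves a constant semisimple linear system. Since it is a Laurent series in $u^{-1}$, it is constant. Hence $\lambda(u)g\lambda(u)^{-1}$ is regular at $\infty$, and its value $g_\infty\in\check G$ takes $X(1)$ to $X'(1)$.

Equivariance shows that $\theta$ fixes $g_\infty$. Since $g$ is polynomial in $z$, the matrix $g_\infty$ has only nonpositive $\lambda$-weights. So it lies in the $\theta$-fixed part of the parabolic subgroup defined by $-\lambda$. This fixed group has connected Levi factor $Z_H(\lambda)=H(0)$, so it is $Q$.

Conversely, gauging $\nabla^X$ by $q\in Q$ gives $t\partial_t+qX+r$ with $r\in\mathfrak r$. If $X$ is special, Lemma 6 applies. ∎

## 6. Proofs of the main results

### 6.1 Choice of the highest weight

We may replace $\check x$ by a $W^\sigma$-conjugate. This transports all the data by an element of $H$ and preserves (1).

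Call the grading defined by $-\rho/m$ *principal*. In it, $t^kv$ has degree $mk-\operatorname{ht}v$.

For $\mu\in\mathbb X$ we have $\mu\in X_*(\check T)+(1-\sigma)\check{\mathfrak t}$. So there is $a\in\check T$ such that $n_\mu=a\cdot(e\mu)(z)$ is equivariant. The map $\operatorname{Ad}n_\mu^{-1}$ lowers the exponent of $t$ by $\alpha(\mu)$ on vectors of weight $\alpha$. It carries the principal grading to the grading defined by $\mu-\rho/m$.

**Lemma 8.** *After replacing $\check x$ by a $W^\sigma$-conjugate, we have $\check x=\mu-\rho/m$, where $\mu\in\mathbb X$ is dominant and some $W^\sigma$-conjugate of $\mu$ is strictly dominant for $L$.*

*Proof.* The points $\check x$ and $-\rho/m$ are conjugate under $\mathbb X\rtimes W^\sigma$. The stabilizer of $-\rho/m$ is transitive on the alcoves around that point. For small $\varepsilon>0$, one of these open alcoves contains $-(1/m+\varepsilon)\rho$. So we can arrange that $\check x=\mu-\rho/m$ and that
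$$\mu-(1/m+\varepsilon)\rho\ \text{ lies in an open alcove with vertex }0.\tag{4}$$

The element $\operatorname{Ad}(n_\mu^{-1})f$ has degree one. Its exponents of $t$ are the values of the simple roots on $\mu$. By (1), $\mu$ is dominant.

Let $0\ne t^kv\in\check{\mathfrak L}$, where $k>0$ and $v$ has a positive weight $\alpha$ with $\alpha(\mu)=0$. The affine root $k+\alpha$ is positive at the point (4). Hence
$$\operatorname{ht}\alpha<mk.\tag{5}$$

The root system of $L$ is $W^\sigma$-conjugate to that of the reductive quotient at $-\rho^\vee/m$. It suffices to show that no root of the latter is orthogonal to $\mu$.

If $e>1$, identify $\mathfrak g$ with $\check{\mathfrak g}$. The positive roots in question come from elements $t^kv$ with $\operatorname{ht}\alpha=mk$. So (5) gives the claim.

If $e=1$, the roots in question are the roots of $G$ whose height is divisible by $m$. The roots of $\check G$ vanishing on $\mu$ form a standard Levi subsystem. By (5) with $k=1$, its components have Coxeter numbers at most $m$. Dual root systems have the same Coxeter number. So every positive root of $G$ orthogonal to $\mu$ has height less than $m$. ∎

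### 6.2 From the oper to the θ-connection

Construct $M$ from the strictly $L$-dominant conjugate of this $\mu$. Let $\phi$ be stable, and let $\chi$ be a joint eigenvalue on $M_\phi$.

**Proposition 9.** *There is a special vector $X(\chi)$, matching $\phi$ and depending polynomially on $\chi$, such that $\mathcal E_\phi\cong\nabla^{X(\chi)}$.*

*Proof.* By Proposition 2 and Lemma 1, $\mathcal E_\phi\cong t\partial_t+B$, where $B=\sum_{k\ge0}t^kB_k$ has principal degree at most one. Its degree one part is
$$f+\sum_{d_i/m\in K_i}F_i(\phi(1))\,t^{d_i/m}p_i,$$
which has the same invariants as $\phi$.

By Lemma 1(a) and Kostant's theorem, a unique element of $\exp\check{\mathfrak n}$ conjugates $B_0$ to $f-\mu$. By uniqueness it is fixed by $\sigma$. It preserves the principal filtration and the degree one part. So we may assume $B_0=f-\mu$.

We now apply the gauge reduction used for nilpotent opers in [FGa, §2], keeping track of degrees. Let $\check{\mathfrak g}_{\mu\le k}$ and $\check{\mathfrak g}_{\mu>k}$ be the indicated sums of eigenspaces of $\operatorname{ad}\mu$. Gauging by $\exp(t^ky)$ leaves the lower coefficients unchanged and subtracts
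$$(k-\operatorname{ad}\mu+\operatorname{ad}f)\,y$$
from $B_k$. Since $\mu$ is dominant, this operator preserves $\check{\mathfrak g}_{\mu\le k}$. On the quotient it is triangular with nonzero diagonal entries.

So for $k=1/e,2/e,\dots$ in turn, a unique $t^ky\in\check{\mathfrak L}$ with $y\in\check{\mathfrak g}_{\mu>k}$ achieves $B_k\in\check{\mathfrak g}_{\mu\le k}$. Each $y$ is nilpotent, and only finitely many steps are nontrivial.

The element $\operatorname{Ad}(n_\mu^{-1})(t^ky)$ involves only negative powers of $t$. By (1), $t^ky$ has principal degree at most zero. Each step therefore keeps $B$ in degree at most one and conjugates its degree one part.

Finally, gauge by $n_\mu^{-1}$. We obtain
$$\mathcal E_\phi\cong t\partial_t+Y,\qquad Y=\operatorname{Ad}(n_\mu^{-1})B+\mu\in\check{\mathfrak L}_{\le1}.$$
The conditions on the $B_k$ say that $Y$ is polynomial in $z$. Its degree one part $X(\chi)$ matches $\phi$ and is polynomial in $\chi$.

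The residue $N=Y(0)$ is conjugate to the $\mu$-weight zero part of $f$ plus terms of positive $\mu$-weight. So $N$ is nilpotent.

If $t^ky$ is the leading term of a horizontal section of the adjoint connection, then $(k+\operatorname{ad}N)y=0$. Hence $k=0$ and $y\in\mathfrak h^N$. By Proposition 4, $\dim\mathfrak h^N\ge h^0\ge|\Phi|/m$. Now apply Lemma 6. ∎

### 6.3 Proof of Theorem A

The isomorphism class of $\mathcal E_\phi$ depends only on the $L$-orbit of $\phi$. By Proposition 9 and Lemma 7, the stable $X$ with $\nabla^X\cong\mathcal E_\phi$ form one $Q$-orbit of special vectors matching $\phi$. Let $\Sigma\subset\check{\mathfrak L}_1^{\rm st}$ be the union of these orbits. Each fibre of $\Sigma\to\mathfrak c^{\rm st}$ is one $Q$-orbit.

We first show that $\Sigma$ is closed in the stable locus. Choose a section $\kappa:\mathfrak c\to V^*$. Let $Z$ be the variety of pairs $(c,\chi)$, where $c\in\mathfrak c^{\rm st}$ and $\chi$ is a joint eigenvalue on $M_{\kappa(c)}$. By Lemma 1(b), $Z$ is finite and surjective over $\mathfrak c^{\rm st}$.

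The group $\check G_0$ acts properly on the stable locus. So the map
$$Q\times Z\to\check{\mathfrak L}_1^{\rm st},\qquad(q,c,\chi)\mapsto qX(\chi),$$
is proper. Its image $\Sigma$ is therefore closed, and
$$\dim\Sigma=\dim Q+\dim\mathfrak c=\dim\check{\mathfrak L}_1-\dim\mathfrak r.$$

By Vinberg's theorem, $H(0)$ has finitely many orbits in $\mathfrak h(1)$. For an orbit $\mathcal O$ of codimension $\dim\mathfrak r$, put
$$\Sigma_{\mathcal O}=\{X\in\check{\mathfrak L}_1^{\rm st}:X(0)\in\mathcal O\}.$$
This set is $Q$-stable. If it is nonempty, it is irreducible of dimension $\dim\Sigma$. It is closed in the stable locus, because Lemma 5 excludes the orbits in the boundary of $\mathcal O$.

Finitely many such sets cover $\Sigma$. Hence $\Sigma$ contains a nonempty one, which we call $\Sigma_{\mathcal O_P}$.

Since $\check G_0/Q$ is projective, $\check G_0\cdot\Sigma_{\mathcal O_P}$ is closed in the stable locus. So the image of $\Sigma_{\mathcal O_P}$ in $\mathfrak c^{\rm st}$ is closed. It is also dense, because the nonempty fibres have dimension $\dim Q$. Thus $\Sigma_{\mathcal O_P}$ meets every fibre of $\Sigma\to\mathfrak c^{\rm st}$. Each fibre is one $Q$-orbit, so $\Sigma=\Sigma_{\mathcal O_P}$. Uniqueness of $\mathcal O_P$ is clear. ∎

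### 6.4 Proof of Corollary B

If $s_0>0$, then $Q=\check G_0$, and (V2) gives part 1. If $s_0=0$, then $\mathcal O_P$ has positive codimension, which gives part 2.

By (3) and (V1), the adjoint connection on the $t$-line has irregularity $|\Phi|/m$ at $\infty$ and no horizontal sections there. So its middle extension to $\mathbb P^1$ has $H^0=H^2=0$. The Euler characteristic formula gives $\dim H^1=|\Phi|/m-h^0$. This is zero by Proposition 4. ∎

### 6.5 Proof of Theorem C

The monodromy of $\nabla^X$ at $0$ is conjugate to $\exp X(0)$. So the first assertion follows from Theorem A and [Yun, Theorem 4.5].

For the second, we may assume $s_0=0$. Let $X$ be stable, with stabilizer $S\subset\check G_0$. Apply Lemma 3 to $\check{\mathfrak g}$ and $\Lambda_0$. It shows that the finite group $S$ acts irreducibly on the projective representation $\Omega$ of $\check G_0$.

The highest weight line $\mathbb Cv\subset\Omega$ has stabilizer $Q$. The big cell $\exp(\mathfrak r^-)Q$ consists of the elements $g$ for which $gv$ has nonzero component along $v$.

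By Theorem A there is $g_1\in\check G_0$ with $g_1^{-1}X\in\Sigma$. The vectors $sg_1v$, for $s\in S$, span $\Omega$. Hence $sg_1=gq$ for some $s\in S$, $g\in\exp\mathfrak r^-$ and $q\in Q$. Then $g^{-1}X=qg_1^{-1}X\in\Sigma$, as required. ∎
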